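# Every action of a mapping class group is W\*-superrigid

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that crossed products by arbitrary free ergodic probability measure preserving actions of non-exceptional mapping class groups have a unique Cartan subalgebra up to unitary conjugacy. With Kida's orbit equivalence theorem, this shows that all these actions are stably W\*-superrigid, in every genus. We also prove uniqueness of the Cartan subalgebra for all non-elementary relatively hyperbolic groups, with no hypothesis on the peripheral subgroups. The proof replaces weak amenability by an approximate Cotlar identity.

## 1. Introduction

A countable group $\Gamma$ is *Cartan-rigid* if, for every free ergodic probability measure preserving (pmp) action $\Gamma\curvearrowright X$, the algebra $L^\infty(X)$ is the only Cartan subalgebra of $L^\infty(X)\rtimes\Gamma$ up to unitary conjugacy. We call an action *stably W\*-superrigid* if every free ergodic pmp action with a stably isomorphic crossed product is stably conjugate to it. Stable conjugacy means conjugacy up to induction from finite index subgroups and division by finite normal subgroups.

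Houdayer, Popa and Vaes [HPV] found amalgamated free products all of whose actions are stably W\*-superrigid. Mapping class groups are natural candidates for the same property, because Kida [Ki] proved that all their actions are superrigid for orbit equivalence. The missing step is uniqueness of the Cartan subalgebra.

### Previous results

* Building on [OP], Popa and Vaes proved Cartan-rigidity for non-elementary free and hyperbolic groups [PV1, PV2]. Ioana proved it for a large class of amalgamated free products [Io].
* Chifan, Ioana and Kida [CIK] treated central quotients of braid groups and mapping class groups of genus at most two. They also treated relatively hyperbolic groups under a residual finiteness hypothesis on the peripheral subgroups. See [CK] for surface braid groups and [CTY] for recent results on special relatively hyperbolic groups.
* Mapping class groups [HHL], and indeed all countable acylindrically hyperbolic groups [OTY], are properly proximal. By [BIP], this controls their *weakly compact* Cartan subalgebras.

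The results above on arbitrary Cartan subalgebras all rely on weak amenability of the group or of an auxiliary group. Weak amenability is an open question for mapping class groups [Ve, Question 6.7], and it fails for many relatively hyperbolic groups.

### New results

Let $\Sigma$ be a connected orientable surface of genus $g$ with $n$ punctures. We always assume $\xi(\Sigma):=3g-3+n\ge2$. Write $\mathrm{Mod}^\pm(\Sigma)$ for the extended mapping class group.

Tracial von Neumann algebras other than ultrapowers and their subalgebras are assumed to have separable predual, and subalgebras are unital. A subalgebra $B\subset M$ is *regular* if its normalizer generates $M$. Following Popa [Po2], we write $B\prec_MA$ if there is no sequence of unitaries $b_n\in B$ with $\|E_A(xb_ny)\|_2\to0$ for all $x,y\in M$.

**Theorem A.** *Let $\Gamma$ be either*

1. *a subgroup of $\mathrm{Mod}^\pm(\Sigma)$ containing two independent pseudo-Anosov elements, or*
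2. *a countable group that is not virtually cyclic and is hyperbolic relative to finitely many proper subgroups.*

*Let $\Gamma\curvearrowright(A,\tau)$ be any trace preserving action and $M=A\rtimes\Gamma$. Then every regular amenable von Neumann subalgebra $B\subset M$ satisfies $B\prec_MA$.*

**Corollary B.** *If $\Gamma$ is as in Theorem A, then $L\Gamma$ has no Cartan subalgebra. All these groups, and their finite direct products, are Cartan-rigid.*

**Corollary C.** *Let $\Gamma$ be a finite index subgroup of $\mathrm{Mod}^\pm(\Sigma)$, or a finite direct product of such groups. Then every free ergodic pmp action of $\Gamma$ is stably W\*-superrigid. The same holds for handlebody groups of genus at least three, and for the Torelli groups and Johnson kernels covered by the orbit equivalence theorem of [CK].*

To our knowledge, these results are new for mapping class groups of every genus $g\ge3$ and for general relatively hyperbolic groups. We do not treat all acylindrically hyperbolic groups, nor higher rank lattices.

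### Method

An amenable subalgebra $B\subset M$ has central states on $\mathbb B(L^2M)$. As in [OP, PV1, BIP], we seek one whose restriction to a space of boundary operators is invariant under the normalizer of $B$.

Our main observation is that a Cotlar identity makes the set of these restrictions *weakly compact*, so that the Ryll-Nardzewski theorem applies (Section 3). Cotlar identities for free groups are due to Mei and Ricard [MR]; see also [GPX].

Section 4 derives an approximate Cotlar identity from two properties of a hyperbolic graph. It uses an averaging procedure modelled on Mineyev's [Mi] and Schur multiplier estimates in the spirit of [Oz]. Sections 5 and 6 verify the two properties for curve graphs and for fine graphs.

## 2. Schur multipliers

A kernel $k:I\times J\to\mathbb C$ is a *Schur multiplier* if $k(i,j)=\langle v_i,w_j\rangle$ for bounded families in a Hilbert space. Its norm $\|k\|_S$ is the infimum of $\sup\|v_i\|\sup\|w_j\|$.

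Schur multipliers form a Banach algebra under the pointwise product. The norm does not increase if we pull back rows and columns along arbitrary maps, or replace columns by averages of columns. A function of one variable has its supremum norm. An equality kernel $1[f(i)=f'(j)]$ has norm at most one. We use three further facts.

**(S1)** If $f,f'$ are real and $|f(i)-f'(j)|\le\varepsilon$ on the support of $k$, then $\|(f(i)-f'(j))k(i,j)\|_S\le\varepsilon\|k\|_S$. Indeed, the identity function on $[-\varepsilon,\varepsilon]$ extends to a triangle wave whose Fourier coefficients have absolute sum $\varepsilon$.

**(S2)** If $(g,h)\mapsto f(g^{-1}h)$ is a Schur multiplier on $\Gamma$, then $au_g\mapsto f(g)au_g$ is a normal completely bounded map on every tracial crossed product $A\rtimes\Gamma$. This follows from [BO, Appendix D] and the embedding $au_g\mapsto au_g\otimes u_g$.

**(S3)** We construct Schur multipliers using *protocols*, as in [HHH]. Alice knows $i$ and Bob knows $j$. There is no restriction on what they compute privately. In each round, either one player announces a bit, or each privately names an object and both are told whether the two objects are equal. The number of rounds is bounded independently of $(i,j)$.

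If a protocol decides a relation, then the indicator of that relation is a Schur multiplier. Indeed, there are finitely many transcripts. The indicator of each is a finite product of functions of one variable, equality kernels and their complements. Note that a protocol can compare two lists of bounded length, after which both players know the common entries.

## 3. A criterion for uniqueness of Cartan subalgebras

Let $|\cdot|$ be an unbounded, symmetric, subadditive length function on a countable group $\Gamma$. The balls $\Gamma_R=\{g:|g|\le R\}$ may be infinite.

**Theorem 3.1.** *Assume the following.*

**(H1)** *For every $R$, the kernel $1_{\Gamma_R}(g^{-1}h)$ is a Schur multiplier.*

**(H2)** *For every $R$ there is $R'$ such that $h\Gamma_R\cap\Gamma_Rk$ is finite whenever $|h|>R'$ and $k\in\Gamma$.*

**(H3)** *There is a function $\psi:\Gamma\to[0,1]$ with the following properties.*

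* *(i) For each $h$, we have $\psi(gh)-\psi(g)\to0$ as $|g|\to\infty$.*
* *(ii) The kernel*
$$e(g,t)=\big(\psi(t)-\psi(g)\big)\big(\psi(g^{-1}t)-\psi(g^{-1})\big)$$
*is a Schur multiplier, and the norm $\varepsilon_R$ of its restriction to the rows $|g|>R$ tends to $0$.*
* *(iii) No state on $\ell^\infty(\Gamma)$ takes the same value on all left translates of $\psi$.*

*Then every regular amenable subalgebra $B$ of a tracial crossed product $M=A\rtimes\Gamma$ satisfies $B\prec_MA$.*

Replacing $B$ by $B\vee\mathcal Z(M)$, we may assume $\mathcal Z(M)\subset B$. Let $\mathcal G$ be the normalizer of $B$ in $\mathcal U(M)$.

We view $M\subset L^2(M)\subset L^1(M)$. We also let $M$ act on $L^2(M)$ by left multiplication, and write $T(c)$ for an operator $T$ applied to a vector $c$. Define Fourier multipliers on $L^2(M)$ by
$$P_R(au_g)=1_{\Gamma_R}(g)au_g,\qquad D(au_g)=\psi(g)au_g,\qquad D'(au_g)=\psi(g^{-1})au_g .$$
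Thus $D'(y)=D(y^*)^*$. Our space of boundary operators is
$$\mathcal S=\operatorname{span}(M\cup MDM)\subset\mathbb B(L^2M).$$

Fix a free ultrafilter $\omega$ on $\mathbb N$. The bounded sequences whose Fourier supports lie in some fixed ball define a $*$-subalgebra of $M^\omega$. Let $N$ be its weak closure, which contains $M$. By (H1) and (S2), each $P_R$ acts on $M^\omega$, and $P_R(x)\to E_N(x)$ in $\|\cdot\|_2$ as $R\to\infty$.

Call $x=(x_k)\in M^\omega$ *long* if $E_N(x)=0$. Equivalently, $\lim_\omega\|P_R(x_k)\|_2=0$ for all $R$. Long elements form a self-adjoint $M$-bimodule.

### 3.1. The Cotlar identity

**Lemma 3.2.** *For $y,c\in M$, the element*
$$\mathcal E(y,c)=D\big(yD(c)\big)-D(y)D(c)-D\big(D'(y)c\big)+DD'(y)\,c\in L^1(M)$$
*belongs to $L^2(M)$, and for every $R$,*
$$\|\mathcal E(y,c)\|_2\le\big(\|e\|_S\|P_R(y)\|_2+\varepsilon_R\|y\|_2\big)\|c\|. \tag{1}$$
*Moreover, $\|D(c)\|_4\le C\|c\|$ for a constant $C$.*

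*Proof.* Let $Q_t$ be the projection onto $L^2(A)u_t$. First suppose that $y=\sum y_g$ is a finite sum with $y_g\in Au_g$. Comparing Fourier coefficients gives
$$\mathcal E(y,c)=\sum_{g,t}e(g,t)\,Q_t(y_gc).$$
If $e(g,t)=\langle v_g,w_t\rangle$ on the relevant rows, orthogonality of the $Q_t$ gives
$$\|\mathcal E(y,c)\|_2\le\sup\|w_t\|\,\Big\|\sum_gy_gc\otimes v_g\Big\|\le\sup\|w_t\|\sup\|v_g\|\,\|y\|_2\|c\|.$$
Apply this separately to $P_R(y)$ and $y-P_R(y)$ to get (1). The general case follows from Kaplansky's density theorem, since all four terms converge in $L^1$.

Now pair $\mathcal E(y,c)$ with $c$. The last three terms are estimated directly by Cauchy–Schwarz, so (1) gives
$$|\tau\big(yD(c)D(c)^*\big)|=|\langle D(yD(c)),c\rangle|\le C^2\|y\|_2\|c\|^2 .$$
Hence $\|D(c)D(c)^*\|_2\le C^2\|c\|^2$. ∎

**Lemma 3.3.** *Let $(x_k)$ be long and let $S,T\in\mathcal S$. Then, uniformly in the unitaries $a,c\in M$ as $k\to\omega$,*
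$$|\langle Sx_kT(c),ac\rangle|\le2\|T\|\,\|S(x_k)\|_2+2\|S\|\,\|T^*(x_k^*)\|_2+\|S\|\,\|x_k\|\,\|T(1)\|_2+o(1). \tag{2}$$

*Proof.* For every long $(x_k)$ and every $n\in M$,
$$\|D(x_kn)-D(x_k)n\|_2\to0,\qquad\|D'(nx_k)-nD'(x_k)\|_2\to0. \tag{3}$$
The first statement follows from (H3)(i) when $n\in Au_h$. It extends to all $n$ by Kaplansky's theorem, because Lemma 3.2 bounds the norm in question by a constant times $\|x_k\|\|n\|_4$. The second statement follows by taking adjoints.

We claim that there are $z_k\in L^2(M)$, independent of $c$, such that
$$Sx_kT(c)=S(x_k)\,T(c)+S\big(T^*(x_k^*)^*\,c\big)-z_kc+o(1) \tag{4}$$
in $L^1(M)$, uniformly for $\|c\|\le1$. The claim is bilinear in $S$ and $T$. If either belongs to $M$, it holds without an error term for a suitable $z_k$.

So let $S=mDm'$ and $T=nDn'$. Then $T^*(x_k^*)^*=D'(x_kn)n'$. The sequence $y_k=m'x_kn$ is long, so $m\,\mathcal E(y_k,n'c)\to0$ uniformly by (1). Expanding this expression and using (3) gives (4), with $z_k=mDD'(y_k)n'$.

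Pair (4) with $ac$. The first two terms on the right contribute at most $\|S(x_k)\|_2\|T\|$ and $\|S\|\|T^*(x_k^*)\|_2$. The third contributes $-\tau(a^*z_k)$, which does not depend on the unitary $c$. Subtracting the same identity for $c=1$ proves (2). ∎

### 3.2. Weak compactness of central states

**Proposition 3.4.** *We have $B^\omega\subset N$.*

*Proof.* Suppose that $a=(a_k)\notin N$, where $a_k\in\mathcal U(B)$. Then $x=a-E_N(a)$ is long and $\tau(a^*x)\ne0$. After multiplying $x$ on the right by a suitable element of $B'\cap M$, we have a long element $x=(x_k)$ such that
$$p:=E_{B'\cap M}(a^*x)$$
is a nonzero projection.

By Connes' theorem, $B$ is generated by an increasing sequence of finite dimensional algebras $B_j$. For a bounded norm continuous function $f$ on $\mathcal U(B)$, put
$$\mathbb E_bf(b)=\lim_{j\to\omega}\int_{\mathcal U(B_j)}f(b)\,db .$$

Let $\mathcal K$ be the set of $B$-central states on $\mathbb B(L^2M)$ that lie in the weak\* closed convex hull of the states $T\mapsto\langle T(c),c\rangle$, $c\in\mathcal U(M)$. Every state $\Omega$ in this hull restricts to $\tau$ on $M$, and hence
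$$|\Omega(mT)|,\ |\Omega(Tm)|\le\|m\|_2\|T\|\qquad(m\in M). \tag{5}$$
The set $\mathcal K$ is convex, weak\* compact and invariant under $\operatorname{Ad}\mathcal G$. It is nonempty, because (5) shows that $T\mapsto\mathbb E_b\langle T(b),b\rangle$ is $B$-central.

Define a seminorm on $\mathcal S$ by
$$q(T)^2=\mathbb E_b\lim_{k\to\omega}\Big(\|T^*(b^*x_k)\|_2^2+\|T^*(b^*x_k^*)\|_2^2+\|T(b^*)\|_2^2\Big).$$
It is bounded and satisfies the parallelogram law.

**Step 1.** *There is a constant $C$ such that*
$$|\Omega(pT)|^2\le C\|T\|\,q(T)\qquad(\Omega\in\mathcal K,\ T\in\mathcal S). \tag{6}$$

Let $(H,\zeta)$ be the GNS space and cyclic vector of $\Omega$. Since $\Omega$ is $B$-central, the formula $\rho(b)S\zeta=Sb\zeta$ defines unitaries for $b\in\mathcal U(B)$, and these commute with $\mathbb B(L^2M)$. The map $\rho$ is continuous from $\|\cdot\|_2$ to the strong topology.

The subspace $H_0=\overline{\mathcal S\zeta}$ is invariant under $M$ and $\rho$. The action of $M$ on $H_0$ is normal, because Lemma 3.2 gives
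$$\|yS\zeta\|\le\sup_{c\in\mathcal U(M)}\|yS(c)\|_2\le C_S\|y\|_4\qquad(S\in\mathcal S,\ y\in M).$$

Put $\sigma(b)=b\rho(b)^*$. Let $P$ be the projection of $H_0$ onto the $\sigma$-invariant vectors. By the continuity just noted, $P=\mathbb E_b\sigma(b)$ weakly. Put $\eta=PT\zeta$, and let $W$ be the weak limit along $\omega$ of $\rho(a_k)^*x_k$.

We have $\rho(b)\eta=b\eta$ for all $b\in\mathcal U(B)$. The vector functional of $\eta$ on $M$ is therefore normal and $B$-central, so it factors through $E_{B'\cap M}$. Also $p\zeta$ is $\sigma$-invariant. Consequently
$$\langle W\eta,\eta\rangle=\lim_\omega\langle a_k^*x_k\eta,\eta\rangle=\|p\eta\|^2\ge|\langle\eta,p\zeta\rangle|^2=|\Omega(pT)|^2. \tag{7}$$

For $b_1,b_2\in\mathcal U(B)$, put $T_i=b_iTb_i^*$. Since (2) is uniform in $c$, it passes to $\Omega$. This gives
$$\begin{aligned}|\langle W\sigma(b_2)T\zeta,\sigma(b_1)T\zeta\rangle|&=\lim_\omega|\Omega(a_k^*T_1^*x_kT_2)|\\&\le C'\|T\|\lim_\omega\big(\|T^*(b_1^*x_k)\|_2+\|T^*(b_2^*x_k^*)\|_2+\|T(b_2^*)\|_2\big),\end{aligned}$$
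where $C'$ depends only on $\sup\|x_k\|$. Averaging over $b_1$ and $b_2$ and using (7) proves (6).

**Step 2.** For $m\in M$ put $\mathcal K_m=\{\Omega(m\,\cdot)|_{\mathcal S}:\Omega\in\mathcal K\}\subset\mathcal S^*$. *There is a nonzero central projection $z\in M$ such that $\mathcal K_z$ is compact in the weak topology $\sigma(\mathcal S^*,\mathcal S^{**})$.*

Recall Grothendieck's lemma: a subset of a Banach space is relatively weakly compact if, for each $\varepsilon>0$, it lies within distance $\varepsilon$ of a weakly compact set.

By (6), every $f\in\mathcal K_p$ satisfies $|f(T)|\le\varepsilon\|T\|+C\varepsilon^{-1}q(T)$. By the Hahn–Banach theorem, $f=f_1+f_2$ with $\|f_1\|\le\varepsilon$ and $|f_2|\le C\varepsilon^{-1}q$. The set of all such $f_2$ is the image of a Hilbert space ball under a bounded operator. Hence $\mathcal K_p$ is relatively weakly compact.

Let $I$ be the set of $m\in M$ for which $\mathcal K_m$ is relatively weakly compact. It is a right ideal, and it is $\|\cdot\|_2$-closed by (5). It is stable under left multiplication by $v\in\mathcal G$, since
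$$\Omega(vmT)=(\Omega\circ\operatorname{Ad}v)(mTv).$$
As $B$ is regular, $I=Mz$ for a central projection $z\ge p$. Finally, $\mathcal K_z$ is weak\* compact and therefore weakly closed.

**Step 3.** The group $\mathcal G$ acts on $\mathcal S^*$ by linear isometries preserving the weakly compact convex set $\mathcal K_z$. By the Ryll-Nardzewski theorem, it fixes some $f=\Omega(z\,\cdot)|_{\mathcal S}$. Thus $f(vT)=f(Tv)$ for $v\in\mathcal G$. By (5) and regularity, this holds for all $v\in M$. In particular, $f(u_gDu_g^*)=f(D)$ for all $g\in\Gamma$.

Since $z\in B$, the functional $\tau(z)^{-1}\Omega(z\,\cdot)$ is a state. Its restriction to the Fourier multipliers $\ell^\infty(\Gamma)\subset\mathbb B(L^2M)$ contradicts (H3)(iii). ∎

### 3.3. Proof of Theorem 3.1

By Proposition 3.4, there is $R$ such that $\|b-P_R(b)\|_2\le1/4$ for all $b\in\mathcal U(B)$. Let $C_R$ be the norm of $P_R:M\to M$, and take $R'$ from (H2).

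Suppose $B\not\prec_MA$. Choose $b_n\in\mathcal U(B)$ all of whose Fourier coefficients tend to zero in $\|\cdot\|_2$. Fix $u\in\mathcal G$, put $b_n'=ub_nu^*$, and consider the forms
$$\beta_n(y,y')=\langle yP_R(b_n),P_R(b_n')y'\rangle .$$
They satisfy $|\beta_n(y,y')|\le C_R^2\|y\|_2\|y'\|_2$. Since $ub_n=b_n'u$, we also have $|\beta_n(u,u)|\ge1/2$.

By (H2), $\beta_n(y,y')\to0$ when $y\in Au_h$ with $|h|>R'$ and $y'\in Au_k$. By density, $\beta_n(u-P_{R'}(u),u)\to0$. Hence
$$\|P_{R'}(u)\|_2\ge\kappa:=(2C_R^2)^{-1}\qquad\text{for all }u\in\mathcal G. \tag{8}$$

For $x,y\in M$, define a function on $\mathcal G$ by $f_{x,y}(u)=\tau(P_{R'}(xu)u^*y)$. By (S2), we can write $P_{R'}(m)=V^*\pi(m)V'$ as operators on $L^2(M)$, where $\pi$ is a representation of $M$ and $V,V'$ are bounded. Then
$$f_{x,y}(u_1u_2)=\big\langle\pi(u_2)V'(u_2^*),\ \pi(xu_1)^*V(y^*u_1)\big\rangle .$$
By Grothendieck's double limit criterion, $f_{x,y}$ is weakly almost periodic on the discrete group $\mathcal G$. The weakly almost periodic functions on any group carry an invariant mean. Let $Q(x,y)$ be the mean of $f_{x,y}$.

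The bilinear form $Q$ satisfies $|Q(x,y)|\le\|x\|_2\|y\|_2$. For $v\in\mathcal G$ we have $f_{v,y}(u)=f_{1,vy}(vu)$, so $Q(v,y)=Q(1,vy)$. By regularity, $Q(x,y)=Q(1,xy)$ for all $x,y\in M$. Together with (8), this gives
$$\operatorname{mean}_{u\in\mathcal G}\|P_{R'}(u_gu)\|_2^2=Q(u_g,u_g^*)=Q(1,1)\ge\kappa^2\qquad(g\in\Gamma).$$

Since the length is unbounded, there are infinitely many $g_i$ such that the sets $g_i^{-1}\Gamma_{R'}$ are pairwise disjoint. Then $\sum_i\|P_{R'}(u_{g_i}u)\|_2^2\le1$ for every $u\in\mathcal G$. This is a contradiction. ∎

## 4. Cotlar functions on hyperbolic graphs

Let $\mathcal X$ be a connected hyperbolic graph, not necessarily locally finite. From now on $B(x,r)$ denotes a ball in $\mathcal X$.

A *formula* means a first-order formula about vertices, built from equality and adjacency using connectives and quantifiers. For example, "$d(x,y)=n$" is a formula for each $n$. We consider two properties of $\mathcal X$.

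**(F) Finite slices.** Each pair of vertices $a,b$ is joined by a nonempty family of geodesics, called *tight*. Let $G(a,b)$ be the set of their vertices. We require the following.

* For each $n$, the relation "$d(a,b)=n$ and $u\in G(a,b)$" is given by a formula.
* For each $r$ and each sufficiently large $L$, the sets
$$G_r(a,c,b)=B(c,r)\cap\bigcup\{G(a',b'):a'\in B(a,r),\ b'\in B(b,r)\}$$
have uniformly bounded cardinality. Here $d(a,b)=2L$ and $c$ is the midpoint of a geodesic from $a$ to $b$.

**(D) Definable kernels.** For each formula $\Phi(\bar x,\bar y)$ and each $r$, the indicator of "$\Phi(\bar x,\bar y)$ and $\operatorname{diam}(\bar x,\bar y)\le r$" is a Schur multiplier. Its rows are the tuples $\bar x$ and its columns are the tuples $\bar y$.

**Theorem 4.1.** *Let a countable group $\Gamma$ act acylindrically and non-elementarily on a hyperbolic graph $\mathcal X$ satisfying* (F) *and* (D). *Fix a vertex $o$ and put $|g|=d(o,go)$. Then* (H1)–(H3) *hold.*

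Property (H1) is a special case of (D). For (H2), if $g_1,g_2\in h\Gamma_R\cap\Gamma_Rk$, then $g_1g_2^{-1}$ moves both $o$ and $ho$ by at most $2R$. By acylindricity, there are only finitely many such elements when $|h|$ is large. The rest of this section proves (H3).

### 4.1. Preliminaries

Write $|x|=d(o,x)$, and write $(x|y)_p$ for the Gromov product. Choose an integer $\delta\ge1$ with two properties:

* $(x|z)_p\ge\min\{(x|y)_p,(y|z)_p\}-\delta$ for all vertices;
* on any geodesics from $p$ to $x$ and to $y$, the vertices at distance $i\le(x|y)_p$ from $p$ are within $\delta$ of each other.

Fix $L\ge2\delta$ and $K\ge2$ such that the sets $G_{4\delta}(a,c,b)$ in (F) have at most $K$ elements. Choose a geodesic $[p,x]$ for every pair of vertices, and let $[p,x]_i$ be its vertex at distance $i$ from $p$. Put
$$\Lambda_m(p,x)=G_{4\delta}\big([p,x]_{m-L},[p,x]_m,[p,x]_{m+L}\big).$$

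**Lemma 4.2.** *If $(y|x)_p\le m-2L$ and $(y'|x)_p\ge m+2L$, then*
$$d(y,y')=\min\{d(y,w)+d(w,y'):w\in\Lambda_m(p,x)\}.$$

*Proof.* The hypotheses give $(y|y')_p\le m-L$. Hence, for $|i-m|\le L$, every geodesic from $y$ to $y'$ has its vertex at distance $d(p,y')-i$ from $y'$ within $2\delta$ of $[p,x]_i$. Take one such geodesic, and replace its segment between $i=m-L$ and $i=m+L$ by a tight one. The midpoint of the new segment lies in $\Lambda_m(p,x)$. ∎

Call a family of functions $f_i:B(c_i,r)\to\mathbb R$ *uniformly definable* if there are finitely many formulas $\Phi_l(\bar w,z)$ and a radius $r'$ with the following property. For each $i$ there is a tuple $\bar w_i$ in $B(c_i,r')$ such that $f_i(z)$ depends only on $i$ and the truth values of the $\Phi_l(\bar w_i,z)$. Splitting according to these truth values and applying (D), we get
$$\big\|(i,z)\mapsto f_i(z)1_{B(c_i,r)}(z)\big\|_S\le C\sup_i\|f_i\|_\infty , \tag{9}$$
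where $C$ depends only on $r$, $r'$ and the formulas.

For fixed $r$, the restrictions of the functions $d(p,\cdot)$ to balls $B(c,r)$ are uniformly definable. Indeed,
$$d(p,z)-d(p,c)=\min_{l\le K}\big(n_l+d(w_l,z)\big)\qquad(z\in B(c,r)), \tag{10}$$
where the integers $|n_l|$ and $d(c,w_l)$ are bounded in terms of $r$. If $d(p,c)\ge r+4L$, this is Lemma 4.2 applied to $\Lambda_{r+2L}(c,p)$. Otherwise take $w_l=p$.

### 4.2. A Markov chain

Fix a target vertex $p$. The *level* of $x$ is $\lfloor d(p,x)/L\rfloor$. For $x$ of level $j\ge2$, let $N_p(x)$ be the set of midpoints of tight geodesics from $q$ to $z$, where $q$ and $z$ range over the vertices satisfying
$$d(p,q)=(j-2)L,\quad d(q,z)=2L,\quad d(p,z)=jL,\quad(x|z)_p\ge jL-\delta .$$
These midpoints are at distance $(j-1)L$ from $p$. All vertices $q$, $z$ and midpoints involved lie in $B(x,4L)$. Thus $N_p(x)$ depends only on $x$ and the restriction of $d(p,\cdot)$ to this ball, up to adding a multiple of $L$.

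For $c$ with $d(p,c)\ge jL$, let $T_j(p,c)$ be the set of vertices $x$ of level $j$ such that $(x|[p,c]_{jL})_p\ge jL-\delta$.

**Lemma 4.3.** *For $j\ge2$, the sets $N_p(x)$ with $x\in T_j(p,c)$ have a common element. They are all contained in*
$$\Lambda_{(j-1)L}(p,c)\cap B([p,c]_{(j-1)L},\delta)\cap T_{j-1}(p,c).$$

*Proof.* Write $c_i=[p,c]_i$. The choice $q=c_{(j-2)L}$, $z=c_{jL}$ is admissible for every such $x$, which gives a common element.

Any admissible $z$ satisfies $(z|c_{jL})_p\ge jL-2\delta\ge(j-1)L$. So $d(z,c_{jL})\le4\delta$. The vertex $q$ and the midpoint lie on a geodesic from $p$ to $z$. They are therefore within $\delta$ of $c_{(j-2)L}$ and $c_{(j-1)L}$, respectively. The inclusions follow. ∎

Fix $j_0\ge1$ and a vertex $v$ with $|v|=j_0L$; both will be specified shortly. The *chain towards $p$* moves from $x$ to a uniformly random element of $N_p(x)$, and stops once its level is at most $j_0$.

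Apply Lemma 4.3 with $c=x$. It shows that $|N_p(x)|\le K$, and that each later position of level $j$ is within $\delta$ of $[p,x]_{jL}$. Consequently, for $j\ge j_0$,
$$(x|c)_p\ge(j+1)L\ \Longrightarrow\ \text{the position of level }j\text{ of the chain from }x\text{ lies in }T_j(p,c). \tag{11}$$

Define
$$\psi(x)=\mathbb P\big(\text{the chain from }x\text{ towards }o\text{ ends in }B(v,2\delta)\big),\qquad\psi(g)=\psi(go).$$
The construction of the chain is equivariant. So $\psi(g^{-1}x)$ is the probability that the chain from $x$ towards $go$ ends in $B(gv,2\delta)$.

Suppose $(x|y)_o\ge(j+1)L$. By (11) and Lemma 4.3, the chains from $x$ and $y$ can be coupled so that, from level $j$ on, they merge at each step with probability at least $1/K$. Hence there are $C>0$ and $\theta\in(0,1)$ with
$$|\psi(x)-\psi(y)|\le C\theta^{(x|y)_o}. \tag{12}$$
This proves (H3)(i).

We now choose $j_0$ and $v$. Let $s\in\Gamma$ be loxodromic, with fixed points $s^\pm$. Choose $j_0$ such that
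$$j_0L>2\delta+\sup_{n,m\ge0}(s^no|s^{-m}o)_o ,$$
and put $v=[o,s^{n_0}o]_{j_0L}$ for a large $n_0$. Then $\psi(s^no)=1$ and $\psi(s^{-n}o)=0$ for all large $n$. By (12) and north–south dynamics, $\psi(s^ny)\to1$ uniformly for $y$ outside any neighbourhood of $s^-$. Likewise, $\psi(s^{-n}y)\to0$ uniformly outside any neighbourhood of $s^+$.

Suppose that a state on $\ell^\infty(\Gamma)$ takes the value $\lambda$ on all left translates of $\psi$. Push it forward to a mean on $\mathcal X$. The orbit of $s^-$ is infinite. So for each $\varepsilon>0$, some point $h^{-1}s^-$ has a neighbourhood of mass less than $\varepsilon$. Evaluating on $y\mapsto\psi(s^nhy)$ for large $n$ gives $\lambda\ge1-\varepsilon$. The same argument with $s^{-1}$ gives $\lambda\le\varepsilon$. This contradiction proves (H3)(iii).

### 4.3. The Schur estimate

**Lemma 4.4.** *For each $r$, the restrictions of the functions $\psi(g^{-1}\cdot)$ to the balls $B(c,r)$, for $g\in\Gamma$ and $c\in\mathcal X$, are uniformly definable.*

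*Proof.* Put $p=go$. By (F) and (10), on any ball of fixed radius about $c$, the relation $u\in N_p(x)$ is given by one of finitely many formulas with parameters near $c$. The sets $N_p(x)$ have at most $K$ elements. Hence the transition probabilities over a bounded number of steps take finitely many values, and their level sets are also given by such formulas.

If $d(p,c)\le r+(j_0+2)L$, the chain from any $x\in B(c,r)$ stops after boundedly many steps. We conclude by using $p$ and $gv$ as additional parameters.

Otherwise, let $j\ge j_0$ be maximal with $(j+2)L\le d(p,c)-r$. By (11) and Lemma 4.3, the chain from any $x\in B(c,r)$ reaches level $j$ inside $\Lambda_{jL}(p,c)$, after boundedly many steps. Use the at most $K$ elements of this set as additional parameters. For fixed $g$ and $c$, the probabilities of arriving at these elements determine $\psi(g^{-1}x)$. ∎

*Proof of* (H3)(ii). We use rows $g\in\Gamma$ and columns $x\in\mathcal X$. Write $p=go$, $p_n=[o,p]_n$ and $x_n=[o,x]_n$. Constants below do not depend on $n$ or $R$. Put
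$$\chi_n(g,x)=1\big[\,|p|\ge n,\ |x|\ge n,\ d(p_n,x_n)\le\delta\,\big],\qquad k_n=\chi_n-\chi_{n+1}.$$
Then $\sum_{n\ge0}k_n=1$ pointwise, and $\|k_n\|_S\le C$ by (D). On the support of $k_n$ we have
$$|p|,|x|\ge n,\qquad n-\delta\le(p|x)_o\le n+1,\qquad d(p_n,x_n)\le\delta+2 .$$
By (12) and (S1),
$$\|(\psi(x)-\psi(p))\,k_n\|_S\le C\theta^n. \tag{13}$$

We claim that there is a kernel $F_n$ with $\|F_n\|_S\le C$ such that
$$F_n(g,x)=\psi(g^{-1}x)-\psi(g^{-1}o)\ \text{ on }\operatorname{supp}k_n,\qquad\|1_{|g|>R}F_n\|_S\le C\theta^{\max(R-n,0)}. \tag{14}$$

Fix a constant $r$ that is large compared with $\delta$, $L$ and $j_0L$. For $(g,x)\in\operatorname{supp}k_n$, run the chain from $x$ towards $p$ until it first lies in $B(x_n,r)$. Let $\nu$ be the distribution of that position.

The geodesic from $x$ to $p$ follows $[o,x]$ within $\delta$ down to height $n+1$, and each step of the chain lowers the distance to $p$ by at most $2L$. So the chain enters $B(x_n,r)$ no later than it stops. Every earlier position $u$ is within $2\delta$ of some $x_i$ with $i\ge n+r-2\delta$.

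Put $m=n+1+2L$. For each such earlier position $u$ and each $y\in B(u,4L)$, we have $(y|x)_o\ge m+2L$, while $(p|x)_o\le m-2L$. By Lemma 4.2, $d(p,y)$ is determined by $y$ and the distances from $p$ to the elements of $\Lambda_m(o,x)$. Therefore $\nu$ depends only on $x$, $n$ and the *profile*
$$\sigma=\Big(\big(d(p,w)-d(p,p_n)\big)_{w\in\Lambda_m(o,x)},\ \ d(p,p_n)\bmod L\Big).$$
Here we fix an enumeration of each set $\Lambda_m(o,x)$. If $x\in B(x_n,r)$ already, we use the empty profile.

Write $\nu=\nu_{x,n,\sigma}$, and choose this probability measure arbitrarily for profiles that do not occur. The profiles range over a fixed finite set. By (9) and (10), the indicator of each profile agrees on $\operatorname{supp}k_n$ with a kernel $I_{n,\sigma}$ satisfying $\|I_{n,\sigma}\|_S\le C$.

For $|p|\ge n$ put
$$H_n(g,u)=\big(\psi(g^{-1}u)-\psi(g^{-1}o)\big)\,1\big[d(u,p_n)\le r+\delta+2\big],$$
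and put $H_n=0$ on the other rows. On the support of $H_n$ we have $(u|o)_p\ge|p|-n-C$. By (12), Lemma 4.4 and (9),
$$\|H_n\|_S\le C,\qquad\|1_{|g|>R}H_n\|_S\le C\theta^{\max(R-n,0)} .$$
By the Markov property, the kernel
$$F_n(g,x)=\sum_\sigma I_{n,\sigma}(g,x)\int H_n(g,u)\,d\nu_{x,n,\sigma}(u)$$
satisfies (14).

Finally, for $x=to$ we have
$$e(g,t)=\sum_n(\psi(x)-\psi(p))\,k_n(g,x)\,F_n(g,x).$$
By (13) and (14), this series converges in Schur norm, and $\varepsilon_R\le C\sum_n\theta^{\max(R,n)}\to0$. This completes the proof of Theorem 4.1. ∎

## 5. The curve graph

Let $\mathcal X=\mathcal C(\Sigma)$ be the curve graph. It is hyperbolic, and pseudo-Anosov elements act loxodromically [MM1]. The action of $\mathrm{Mod}^\pm(\Sigma)$ is acylindrical [Bo1].

**Theorem 5.1.** *The curve graph satisfies* (F) *and* (D).

The first-order theory of the curve graph is studied in [DKN]. We do not use results from that paper.

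### 5.1. Finite slices

We use the tight geodesics of Masur and Minsky, which exist between any two curves [MM2]. A geodesic $(v_i)$ is tight if $v_i\in V_i$ for multicurves $V_i$ with two properties:

* curves in $V_i$ and $V_j$ are at distance $|i-j|$ when $i\ne j$;
* each interior $V_i$ is the essential boundary of the subsurface filled by $V_{i-1}\cup V_{i+1}$.

A curve belongs to this boundary exactly when it does not cross $V_{i-1}\cup V_{i+1}$, but every curve crossing it does. Two curves cross when they are distinct and non-adjacent, and multicurves have at most $\xi(\Sigma)$ components. So tightness of a geodesic of given length is expressed by a formula.

Bowditch's finiteness theorem ([Bo1]; see [Wa, Theorem B] for this formulation) bounds the number of vertices in $B(c,2\delta)$ that lie on tight geodesics from $B(a,r)$ to $B(b,r)$. It applies whenever $c$ lies on a geodesic from $a$ to $b$, at distance more than $r$ plus a fixed constant from both ends. For large $L$, thin quadrilaterals show that $G_r(a,c,b)$ is covered by boundedly many such balls. This proves (F).

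### 5.2. Subsurface projections

A *domain* is an isotopy class of connected essential subsurfaces other than pairs of pants. We include $\Sigma$ and essential annuli. An annulus has complexity $\xi=0$, and by its boundary we mean its core.

A curve *cuts* $Y$ if its projection $\pi_Y$ to $\mathcal C(Y)$ is nonempty. The boundary $\partial Z$ cuts $Y$ exactly when $Z\subsetneq Y$ or the two domains overlap. If $Y\ne Z$ and $\xi(Y)\ge\xi(Z)$, the only other possibility is that they are disjoint.

Fix a finite filling set of curves $\mu$ that meets every $\mathrm{Mod}(\Sigma)$-orbit. For $g\in\mathrm{Mod}(\Sigma)$, write $\pi_Y(g)=\pi_Y(g\mu)$. Let $d_Y$ denote the diameter of a union of projections. We use the following known facts, in which $E$ is a large constant. Unless otherwise indicated, they come from [MM2].

**(P1)** The set $\pi_Y(g)$ is nonempty and has diameter at most $E$. Two disjoint curves that cut $Y$ are at $d_Y$-distance at most $E$.

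**(P2)** (Behrstock [Be].) If $Y$ and $Z$ overlap, then $\min\{d_Y(g,\partial Z),d_Z(g,\partial Y)\}\le E$.

**(P3)** (Bounded geodesic image.) If $Z\subsetneq Y$ and $d_Z(g,h)>E$, then $d_Y(g,\partial Z)\le d_Y(g,h)+E$.

**(P4)** For each $D$, only finitely many $g$ satisfy $d_Y(1,g)\le D$ for all $Y$.

**(P5)** (Watanabe [Wa, Theorem A].) For each $l$ there is $N$ such that any set of more than $N$ curves contains three curves whose projections to some domain are pairwise more than $l$ apart.

**(P6)** (Finite asymptotic dimension [BF].) For each $K$, the graph $\mathcal C(Y)$ has a cover $\mathcal U_Y$ of bounded multiplicity by sets of bounded diameter, such that every set of diameter at most $K$ lies in a member. The bounds are uniform in $Y$, since there are finitely many topological types. For annuli, $\mathcal C(Y)$ is quasi-isometric to a line.

**(P7)** Let $Z\ne\Sigma$, and let $\mathrm{Mod}_Z$ be the group of mapping classes supported in $Z$. It acts uniformly coboundedly on the unbounded graph $\mathcal C(Z)$, and it fixes all curves that do not cut $Z$. If $Y\ne Z$ is disjoint from $Z$ and $\xi(Y)\ge\xi(Z)$, then $d_Y(g,fg)\le E$ for all $f\in\mathrm{Mod}_Z$.

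For the last assertion, note that $f$ acts trivially on $\mathcal C(Y)$ unless $Y$ and $Z$ are both annuli. In that case $f$ fixes a curve cutting $Y$ and both ends of the quasi-line $\mathcal C(Y)$.

**Lemma 5.2.** *The cardinality of*
$$\mathcal L_D(g,h)=\{Z\ne\Sigma:\ d_Z(g,h)>2E,\ \ d_Y(h,\partial Z)\le D\text{ for all }Y\supsetneq Z\}$$
*is bounded in terms of $D$.*

*Proof.* Let $\gamma$ be a boundary curve of some $Z\in\mathcal L_D(g,h)$, and let $Y$ be a domain cut by $\gamma$. If $Y\supsetneq Z$, then $d_Y(h,\gamma)\le D$. Otherwise $Y$ overlaps $Z$, and (P2) gives $d_Y(g,\gamma)\le E$ or $d_Y(h,\gamma)\le E$.

So no three of these boundary curves are pairwise more than $2\max(D,E)$ apart in any domain. By (P5), their number is bounded. A domain is determined by its boundary up to boundedly many choices. ∎

The next lemma says that a formula cannot measure large twisting.

**Lemma 5.3.** *For each formula $\Phi(x_1,\dots,x_s)$ there is $K$ with the following property. Let $Z\ne\Sigma$ be a domain, let $g_i\in\mathrm{Mod}(\Sigma)$, and let $\alpha_i\in\mu$. Partition the indices into clusters, and let $f_i\in\mathrm{Mod}_Z$ depend only on the cluster of $i$. Suppose that*
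$$d_Z(g_i,g_j)\ge K\quad\text{and}\quad d_Z(f_ig_i,f_jg_j)\ge K$$
*whenever $i$ and $j$ lie in different clusters. Then $\Phi$ has the same truth value on $(g_i\alpha_i)_i$ and on $(f_ig_i\alpha_i)_i$.*

*Proof.* It suffices to treat the following special case. A single cluster $J$ is moved by an element $f$, and the three sets $\{g_i\}_{i\in J}$, $\{fg_i\}_{i\in J}$ and $\{g_i\}_{i\notin J}$ are pairwise at least $K$ apart in $\mathcal C(Z)$. Indeed, by (P7) we can move the clusters one at a time to very distant positions, and then one at a time to their final positions.

Suppose that the special case fails for every $K$. Take an ultraproduct of counterexamples with $K\to\infty$. We may assume that $J$ is constant.

In the ultrapower of the graph $\mathcal C(\Sigma)$, let $U$ be the set of vertices that cut $Z$ and lie at finite $d_Z$-distance from some $g_i$ with $i\in J$. Then $U$ and $fU$ are disjoint. Define an involution $\Theta$ to be $f$ on $U$, to be $f^{-1}$ on $fU$, and to be the identity elsewhere.

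The map $\Theta$ preserves adjacency. If two adjacent vertices both cut $Z$, then (P1) shows that they lie in the same one of the three parts. If one of them does not cut $Z$, it is fixed by $f^{\pm1}$. In either case, $\Theta$ acts on the pair as a single element of $\{1,f,f^{-1}\}$.

Thus $\Theta$ is a graph automorphism. It sends $g_i\alpha_i$ to $fg_i\alpha_i$ for $i\in J$, and it fixes the other $g_i\alpha_i$. Automorphisms preserve $\Phi$, so this contradicts Łoś's theorem. ∎

### 5.3. Proof of (D)

We give a protocol in the sense of (S3). Include the condition $\operatorname{diam}\le r$ in the formula $\Phi$.

Each player writes their curves as $g_i\alpha_i$ with $\alpha_i\in\mu$, and announces the $\alpha_i$. The input is now a tuple $(g_1,\dots,g_s)$, with each entry owned by one player. Put
$$\operatorname{diam}_Y=\max_{i,j}d_Y(g_i,g_j).$$
Let $\mathcal T(\xi,N,D)$ be the set of tuples such that $\operatorname{diam}_Y\le D$ for all domains $Y$ of complexity at least $\xi$, apart from at most $N$ *exceptional* domains of complexity exactly $\xi$.

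The players first check that their own curves have diameter at most $r$. Using (P6) for $\mathcal C(\Sigma)$, they then test whether their first curves lie in a common member of the cover. If a test fails, $\Phi$ is false. Otherwise the tuple lies in $\mathcal T(\xi(\Sigma),0,D)$ for a fixed $D$.

By (P3) and Lemma 5.2, for each $D$ there are $N$ and $D'$ with
$$\mathcal T(\xi+1,0,D)\subset\mathcal T(\xi,N,D'). \tag{15}$$
Indeed, each domain $Z$ of complexity $\xi$ with $\operatorname{diam}_Z>2E$ belongs to some $\mathcal L_{D+E}(g_i,g_j)$. It therefore suffices to prove the following.

**Claim.** *For all $\xi<\xi(\Sigma)$ and all $N,D$, there is a protocol that decides $\Phi$ on $\mathcal T(\xi,N,D)$.*

We use lexicographic induction on $(\xi,N)$, for all $D$ at once. On $\mathcal T(0,0,D)$, the elements $g_i^{-1}g_j$ lie in a fixed finite set by (P4). The players determine them by equality queries. This decides $\Phi$, since $\Phi$ is invariant under $\mathrm{Mod}(\Sigma)$. The case $N=0$, $\xi>0$ follows from (15).

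Now let $N\ge1$. Choose $K>\max(D,2E)$ that works in Lemma 5.3.

**Step 1: list the candidate domains.** For each $i$, the owner of $g_i$ privately lists the domains of complexity $\xi$ in $\mathcal L_{2D+E}(1,g_i)$. These lists have bounded length. By (P3), together they contain every $Z$ of complexity $\xi$ with $\operatorname{diam}_Z>4E$.

If $Z$ is listed, then for every $j$ we have
$$Z\in\mathcal L_{3D+E}(1,g_j)\quad\text{or}\quad d_Z(1,g_j)\le2E .$$
By comparing lists, the players reach one of two situations for each listed $Z$:

* (a) both players know $Z$;
* (b) only one player knows $Z$, and all entries of the other player are within $2E$ of $1$ in $\mathcal C(Z)$.

**Step 2: find clusters.** For each listed $Z$, the players partition the indices into clusters. Different clusters will be at least $K$ apart in $\mathcal C(Z)$, and each cluster will have bounded diameter.

In case (a), call the members of $\mathcal U_Z$ that contain $\pi_Z(g_i)$ the *keys* of $i$. Join two indices if they share a key, and take connected components. By (P6), this needs boundedly many queries and gives the required partition. Any cluster with entries from both players has a key known to both.

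In case (b), the player who knows $Z$ replaces the other player's entries by $1$. That player joins indices at $d_Z$-distance at most $K+2E$ and announces the components. All entries of the other player lie in one cluster.

If every listed $Z$ has a single cluster, the tuple lies in $\mathcal T(\xi,0,D')$ for a fixed $D'$, and induction applies. Otherwise, choose the first $Z$ with at least two clusters. It is exceptional, since $K>D$.

**Step 3: untwist.** The players replace $g_i$ by $g_i'=f_ig_i$, where $f_i\in\mathrm{Mod}_Z$ depends only on the cluster of $i$. They arrange that different clusters remain at least $K$ apart, while the total diameter in $\mathcal C(Z)$ becomes bounded.

In case (a), fix in advance $s$ points of $\mathcal C(Z)$ at sufficiently large but bounded mutual distances. Choose a key for each cluster, taking one known to both players if both own entries of that cluster. By (P7), the key of the $l$-th cluster can be moved near the $l$-th point. Use an element that depends only on $Z$, $l$ and the key, so that both players use the same element.

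In case (b), the cluster containing the entries of the player who does not know $Z$ stays fixed. The other player moves the remaining clusters.

By Lemma 5.3, the truth value of $\Phi$ is unchanged.

**Step 4: count the exceptional domains.** Let $D'\ge4D+2E$ be a fixed bound for the new diameter in $\mathcal C(Z)$. Suppose that $\xi(Y)\ge\xi$ and that the new tuple has diameter greater than $D'$ in $Y$. Then $Y\ne Z$.

If $Y$ is disjoint from $Z$, then (P7) shows that $Y$ was already exceptional.

Otherwise $\partial Z$ cuts $Y$, and $d_Y(g_i',\partial Z)>2D+E$ for some $i$. Put $Y_0=f_i^{-1}Y$, so that $d_{Y_0}(g_i,\partial Z)>2D+E$. If the old diameter in $Y_0$ were at most $D$, then (P2) or (P3) would place some old entry within $D+E$ of $\partial Z$ in $\mathcal C(Y_0)$. Every old entry would then be within $2D+E$, a contradiction.

So $Y_0$ was exceptional. In particular, it has complexity $\xi$ and overlaps $Z$. By (P2), $d_Z(g_i,\partial Y_0)\le E$. Since $K>2E$, the domain $Y_0$ determines the cluster of $i$. It therefore determines $Y=f_iY_0$.

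Thus the new exceptional domains have complexity $\xi$, and they inject into the old exceptional domains other than $Z$. The new tuple lies in $\mathcal T(\xi,N-1,D')$, and induction applies. This proves the Claim and Theorem 5.1. ∎

## 6. Relatively hyperbolic groups

Let $\Gamma$ be as in Theorem A(2). Let $\mathcal X$ be its coned-off Cayley graph with respect to a finite relative generating set. This graph is hyperbolic and has finitely many orbits of edges. It is also *fine*: each edge lies on finitely many circuits of each length [Bo2, Hr]. The action is non-elementary, and it is acylindrical by [Os, Proposition 5.2].

**Theorem 6.1.** *The graph $\mathcal X$ satisfies* (F) *and* (D).

*Proof.* We first note:

$(*)$ For each $n$, the number of simple paths of length at most $n$ between two given vertices is uniformly bounded.

Indeed, fix one such path. Every edge of another such path lies on the fixed path, or on a circuit of length at most $2n$ that shares an edge with it. Now use fineness and the finiteness of the set of edge orbits.

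*Proof of* (F). Declare all geodesics tight. Let $L>4r$, and let $u\in G_r(a,c,b)$ lie on a geodesic from $a'$ to $b'$. The paths $a\to a'\to u$ and $u\to b'\to b$ meet only at $u$. Erasing loops gives a simple path of bounded length from $a$ to $b$ through $u$. So $(*)$ bounds the number of such $u$.

*Proof of* (D). We use the weak reachability sets familiar from sparse graph theory. Let $W_s(x)$ be the set of vertices $v$ that can be reached from $x$ by a path of length at most $s$ on which $v$ minimizes the distance to $o$.

The size of $W_s(x)$ is bounded in terms of $s$. To see this, put $m=\max(0,|x|-s-\delta-1)$. Extend the path from $x$ to $v$ along $[o,v]$ down to $[o,v]_m$, and then by at most $\delta$ edges to $[o,x]_m$. All added vertices are closer to $o$ than $v$ is. Erasing loops gives a simple path of bounded length from $x$ to $[o,x]_m$ through $v$, and $(*)$ applies.

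Let $\Phi(\bar x,\bar y)$ be a formula. Choose $s$ large in terms of its quantifier depth. By comparing lists, Alice and Bob both learn the set
$$Z=\bigcup_iW_s(x_i)\ \cap\ \bigcup_jW_s(y_j),$$
with a common enumeration. Every path of length at most $s$ from $\bar x$ to $\bar y$ meets $Z$, at a vertex of the path closest to $o$.

Delete all edges incident to $Z$. Add unary predicates that name each vertex of $Z$ and its former set of neighbours. Both players know this coloured graph. The old adjacency relation is expressible in it without quantifiers, so $\Phi$ becomes a formula of the same quantifier depth.

The players announce which of their entries equal which vertices of $Z$. Their remaining entries are at distance more than $s$ from each other in the coloured graph.

By Gaifman's locality theorem [Ga], the formula is a Boolean combination of sentences and of formulas about a bounded neighbourhood of the remaining entries. The radius depends only on the quantifier depth. For $s$ large, this neighbourhood is the disjoint union of the two players' neighbourhoods, with no edges between them. The truth value is therefore determined by finitely many formulas that the players can evaluate separately. By (S3), this proves (D). ∎

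## 7. Proofs of the main results

**Theorem A.** By Theorems 5.1 and 6.1, the group $\Gamma$ acts acylindrically and non-elementarily on a hyperbolic graph with (F) and (D). Apply Theorems 4.1 and 3.1. ∎

**Corollary B.** A Cartan subalgebra $B\subset L\Gamma$ would be diffuse, which contradicts $B\prec\mathbb C$.

Now let $\Gamma=\Gamma_1\times\dots\times\Gamma_n$, with each $\Gamma_i$ as in Theorem A. Let $M=A\rtimes\Gamma$ come from a free ergodic pmp action, with $A=L^\infty(X)$, and let $B\subset M$ be a Cartan subalgebra. Put $\Lambda_i=\prod_{j\ne i}\Gamma_j$. Applying Theorem A to $M=(A\rtimes\Lambda_i)\rtimes\Gamma_i$ gives $B\prec_MA\rtimes\Lambda_i$.

By [HPV, Section 4 and Proposition 6], each subgroup $\Lambda<\Gamma$ has an associated projection $z(\Lambda)\in(A\rtimes\Lambda)'\cap M$. It is nonzero exactly when $B\prec_MA\rtimes\Lambda$, and
$$z(g\Lambda g^{-1})=u_gz(\Lambda)u_g^*,\qquad z(\Lambda\cap\Lambda')=z(\Lambda)z(\Lambda').$$
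Since $\Lambda_i$ is normal and $M$ is a factor, $z(\Lambda_i)=1$. Hence $z(\{e\})=1$, so $B\prec_MA$. By [Po1, Theorem A.1], the Cartan subalgebras $A$ and $B$ are unitarily conjugate. ∎

**Corollary C.** The listed subgroups of $\mathrm{Mod}^\pm(\Sigma)$ all contain two independent pseudo-Anosov elements. So all groups in the statement are Cartan-rigid by Corollary B.

Suppose that $L^\infty(Y)\rtimes\Lambda\cong(L^\infty(X)\rtimes\Gamma)^t$. Amplifying $L^\infty(Y)$ by $1/t$ gives a Cartan subalgebra of $L^\infty(X)\rtimes\Gamma$. It is unitarily conjugate to $L^\infty(X)$, so the two actions are stably orbit equivalent.

For these groups, stable orbit equivalence with an arbitrary free ergodic pmp action implies stable conjugacy. This is proved in [Ki] for finite index subgroups of products of mapping class groups, in [HH] for handlebody groups, and in [CK] for Torelli groups and Johnson kernels. ∎
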